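\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\G{\Gamma}
\def\g{\gamma}
\def\<{\langle}
\def\>{\rangle}
\def\ssm{\smallsetminus}
\def\wt{\widetilde}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Cl}{Cl}
\newcommand{\cj}[2]{{}^{#1}#2}

\title[Finite simple groups and the trivial group]{No algorithm separates the finite simple groups from the trivial group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the finite presentations of the trivial group are recursively inseparable from those of the finite simple groups. This strengthens the theorem of Bridson and Wilton that the existence of a non-trivial finite quotient is undecidable. The simple groups may be taken to be alternating, or classical of any given type over any given finite field, whereas every family of bounded rank can be separated from the trivial group. It follows that no computable function of the length of a presentation bounds the order of a finite simple group.
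\end{abstract}

\maketitle

\section{Introduction}

Adyan \cite{Ad} and Rabin \cite{Ra} showed in the 1950s that one cannot decide whether a finite presentation defines the trivial group. The corresponding question about finite quotients remained open until Bridson and Wilton \cite{BW}, building on work of Slobodskoi \cite{Sl}, proved that one cannot decide whether a finitely presented group maps onto a non-trivial finite group. Their theorem has since been refined in two directions. Bridson, Evans, Liebeck and Segal \cite{BELS} restricted the quotient: the existence of a quotient in a given set of finite simple groups is undecidable whenever that set has unbounded rank. One can also restrict the input. The problem is undecidable for non-positively curved square complexes \cite{BW} and for solution groups of linear systems \cite{DS}. The recent construction of a hyperbolic group that is not residually finite \cite{O1} implies, by \cite[Section 9]{BW}, that it is undecidable for hyperbolic groups too.

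In \cite{BW}, the examples that have a non-trivial finite quotient are infinite groups. One might therefore hope for an algorithm that at least answers correctly when the input is a finite group. We show that there is none, even if it need only be correct on groups that are trivial or finite and simple.

Say that an algorithm \emph{separates} two classes of groups if it halts on every finite presentation, answers ``yes'' on the presentations of groups in the first class, and answers ``no'' on those in the second. On other presentations its answer is arbitrary. By a \emph{series} $(\mathbf S_n)_{n\geq5}$ we mean one of the following sequences of simple groups, with $q$ fixed:
\begin{gather*}
\Alt(n),\quad \mathrm{PSL}_n(q),\quad \mathrm{PSp}_{2n}(q),\quad \mathrm{PSU}_{2n}(q),\quad \mathrm{PSU}_{2n+1}(q),\\
\mathrm{P}\Omega^+_{2n}(q),\quad \mathrm{P}\Omega^-_{2n+2}(q),\quad \Omega_{2n+1}(q)\ (q\text{ odd}).
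\end{gather*}
All Turing machines in this paper are deterministic and start on a blank tape. They may accept, reject, or run for ever.

\begin{thmA}\label{t:main}
No algorithm separates the finite simple groups from the trivial group. More precisely, for each series $(\mathbf S_n)$ there is an algorithm that converts a Turing machine $M$ into a finite presentation of a group $G_M$ such that:
\begin{enumerate}
\item if $M$ accepts, then $G_M\cong\mathbf S_n$ for some $n$ greater than the running time of $M$;
\item if $M$ rejects, then $G_M$ is trivial;
\item if $M$ runs for ever, then $G_M$ has no non-trivial finite quotient.
\end{enumerate}
\end{thmA}

The first sentence follows from the second, because no recursive set contains all the accepting machines and none of the rejecting ones. An algorithm for triviality would separate the two classes, and so would an algorithm for the existence of a finite quotient. Thus Theorem \ref{t:main} contains both the undecidability of triviality and the main theorem of \cite{BW}. Its proof uses neither, nor does it use \cite{Sl}. The requirement that the algorithm always halt cannot be dropped, since coset enumeration identifies any group that is known to be finite.

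The next theorem describes the role of the rank. A set of finite simple groups has \emph{bounded rank} if the degrees of its alternating members and the dimensions of its classical members are bounded.

\begin{thmA}\label{t:rank}
Let $\mathcal F$ be a set of finite simple groups.
\begin{enumerate}
\item The groups that have a quotient in $\mathcal F$ can be separated from the trivial group if and only if $\mathcal F$ has bounded rank.
\item If $\mathcal F$ contains all but finitely many terms of some series, then $\mathcal F$ itself cannot be separated from the trivial group.
\item There is a set $S$ of integers, of density one, such that $\{\Alt(n)\mid n\in S\}$ can be separated from the trivial group.
\end{enumerate}
\end{thmA}

So the rank must be unbounded in Theorem \ref{t:main}, and one cannot pass to an arbitrary infinite part of a series, as one can in \cite{BELS}.

Our main tool turns finite combinatorial objects into presentations of alternating groups. A \emph{system} (Definition \ref{d:system}) consists of a finitely presented group $\G$, some distinguished elements $a_j\in\G$, and finitely many local rules for colouring a transitive $\G$-set with a base point. A coloured $\G$-set that obeys the rules is a \emph{model}.

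\begin{thmA}\label{t:tech}
Fix $m\geq10$. There is an algorithm that converts a system into a finite presentation of a group $G$ with the following properties.
\begin{enumerate}
\item If the system has no finite model, then $G$ has no non-trivial finite quotient.
\item Suppose that every $a_j$ has finite order. If the system has no model, then $G$ is trivial. If it has exactly one model $I$ up to isomorphism, and $I$ is finite, then $G\cong\Alt(m|I|^2+2)$.
\end{enumerate}
\end{thmA}

Guralnick, Kantor, Kassabov and Lubotzky \cite{GKKL1} found presentations of $\Alt(n)$ of length $O(\log n)$. Theorem \ref{t:main} shows that some alternating groups have vastly shorter ones. We record this with two other consequences.

\begin{corA}\label{c:cons}
\begin{enumerate}
\item The order of a finite simple group is not bounded by any computable function of the length of a presentation of it.
\item No algorithm separates one series from another.
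\item The existence of a non-trivial finite quotient is undecidable for fundamental groups of compact non-positively curved square complexes, even given that the profinite completion is trivial or a finite alternating group. Granted the main theorem of \cite{O1}, the same holds for torsion-free hyperbolic groups.
\end{enumerate}
\end{corA}

Several of the ideas that we use come from earlier work. The generators in Theorem \ref{t:tech} are of the kind familiar from alternating full groups \cite{Ne}. Infinitely many relations among such generators are deduced from finitely many in \cite{O2}, where commutation is also proved by placing a separating set between two pieces. Our use of independent copies of a group to obtain a family of relations is in the spirit of \cite{OS}. The reduction of the presentations of Carmichael and of Curtis--Steinberg--Tits by means of multiple transitivity is taken from \cite{GKKL1,GKKL2}. The use of elements conjugate to their squares goes back to Higman \cite{Hi}.

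Section \ref{s:seed} converts the halting of a machine into torsion in a group. Section \ref{s:strategy} defines systems and outlines the proof of Theorem \ref{t:tech}, which occupies Sections \ref{s:group} and \ref{s:proof}. Theorem \ref{t:main} is proved for alternating groups in Section \ref{s:alt} and for classical groups in Section \ref{s:classical}. Theorem \ref{t:rank} and Corollary \ref{c:cons} are deduced in Section \ref{s:cons}.

Groups act on the left. We write $\cj gx=gxg^{-1}$ and $[x,y]=xyx^{-1}y^{-1}$.

\section{Torsion from halting}\label{s:seed}

\begin{definition}\label{d:ladder}
Let $a_0,\dots,a_{h-1}$ be elements of a group $\Lambda$, each conjugate to its own square. A \emph{ladder} on a $\Lambda$-set $X$ consists of subsets $D_0,\dots,D_h$, with $D_0=X$ and $D_h=\{o\}$ a single point, and disjoint subsets $U_j,V_j\subseteq D_j$ for $j<h$, such that
\[
a_jD_j=D_j,\qquad a_jU_j=V_j,\qquad D_j\ssm(U_j\cup V_j)\subseteq D_{j+1}.
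\]
\end{definition}

Suppose that $D_j$ is a union of cycles of $a_j$ of odd length and that $D_{j+1}$ meets each of them. Then suitable sets $U_j,V_j$ exist: number each cycle $0,1,\dots,2l$, starting at a point of $D_{j+1}$, and take the points with odd and with positive even numbers respectively.

\begin{proposition}\label{p:seed}
There is an algorithm that converts a Turing machine $M$ into a finitely presented group $\Lambda$ with finite abelianization and elements $a_0,a_1\in\Lambda$, each conjugate to its square, such that if $M$ halts then:
\begin{enumerate}
\item $a_0$ and $a_1$ have finite order;
\item there is a finite $\Lambda$-set $X$ with a ladder, and $|X|$ exceeds the running time of $M$;
\item the action and the ladder can be computed from $M$ in time bounded by a fixed polynomial in $|X|$.
\end{enumerate}
\end{proposition}

We shall use the Steinberg group $\St_4(\mathcal R)$ of a unital ring $\mathcal R$. It is perfect, and its generators $e_{ij}(r)$ map to the elementary matrices in $\mathrm{GL}_4(\mathcal R)$. They satisfy $e_{ij}(r)e_{ij}(s)=e_{ij}(r+s)$ and $[e_{ij}(r),e_{jk}(s)]=e_{ik}(rs)$ for distinct $i,j,k$. Krsti\'c and McCool \cite{KM} proved that $\St_4(\mathcal R)$ is finitely presented whenever $\mathcal R$ is a finitely presented ring.

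\begin{proof}[Proof of Proposition \ref{p:seed}]
Fix a universal machine and write it as a rewriting system, as in \cite{Po}. It has a finite alphabet $Z$ that includes state letters, some of them halting, and finitely many rules $\ell\to\ell'$ with $|\ell|\leq|\ell'|\leq|\ell|+1$. Each side of a rule has exactly one state letter, and that of $\ell$ is not halting. A word with exactly one state letter can be rewritten in at most one way. From $M$ one computes such a word $w_0$, whose successive rewritings $w_0,w_1,\dots$ reach a word $w_t$ with a halting letter if and only if $M$ halts. We arrange that $t$ is then at least $|w_0|$ and at least the running time of $M$.

Put $\nu=|Z|+2$ and $\theta=(16\nu^3)^2$. Let $\tau$ be a central variable. Define $\mathcal R$ to be the quotient of the free algebra $\Z[\tau]\<Z\>$ by the halting letters and the elements $\theta\ell-\tau\ell'$, one for each rule. This ring does not depend on $M$, so we may fix a finite presentation of $\St_4(\mathcal R)$. The commutator relations let us compute a word for $b=e_{12}(w_0)$. Set
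\[
\Lambda=\<\St_4(\mathcal R),a,y\mid bab^{-1}=a^2,\ y^2=1\>,\qquad a_0=a,\quad a_1=yay.
\]
The abelianization of $\Lambda$ has order two.

Suppose that $M$ halts, and put $p=\theta^t$. In $\mathcal R$ we have $pw_0=\tau^tw_t=0$. Hence $b^p=1$ and $a^{2^p-1}=1$, which proves (1).

Next we truncate the computation, much as in \cite{Gu,Sl}. Let $\overline{\mathcal R}$ be the quotient of $\mathcal R$ by $p$ and by all monomials of degree greater than $3t$. We claim that $w_0$ has additive order exactly $p$ in $\overline{\mathcal R}$. Define an additive map $f:\Z[\tau]\<Z\>\to\mathbb Q/\Z$ by setting $f(\tau^jw)=\theta^{-n}$ if $w$ rewrites to $w_t$ in $n$ steps and $j+n=t$, and $f(\tau^jw)=0$ otherwise. By determinism, a word $u\ell v$ rewrites to $w_t$ in $n$ steps if and only if $u\ell'v$ does so in $n-1$ steps. Therefore
\[
f(\theta\tau^ju\ell v)=f(\tau^{j+1}u\ell'v).
\]
The map $f$ vanishes on monomials containing a halting letter, since for these only $n=0$ is possible. It vanishes on monomials of degree greater than $3t$, since $|w_t|\leq2t$ and no rule shortens a word. It also vanishes on multiples of $p$. So $f$ factors through $\overline{\mathcal R}$, and $f(w_0)=1/p$ proves the claim.

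Let $F$ be the image of $\St_4(\mathcal R)$ in $\mathrm{GL}_4(\overline{\mathcal R})$. The image of $b$ in $F$ has order $p$. There are at most $\nu^{3t}$ monomials of degree at most $3t$, so
\begin{equation}\label{e:size}
\log_2|F|\leq16\nu^{3t}\log_2p\leq\sqrt p\,\log_2p<p.
\end{equation}
Thus $|F|\leq\varrho$, where $\varrho=2^p-1$. Choose $\zeta:F\to\Z/p$ with $\zeta(b^{-1}g)=\zeta(g)+1$ for all $g$. Let $X=F\times\Z/\varrho$ and $o=(1,0)$. Let $\St_4(\mathcal R)$ act on the first coordinate by left multiplication, and set
\[
a(g,x)=(g,\ x+2^{\zeta(g)}).
\]
Then $bab^{-1}=a^2$, and the cycles of $a$ are the sets $\{g\}\times\Z/\varrho$, which have odd length. Let $y$ exchange the points $(g,0)$, $g\neq1$, with distinct points $(1,x)$, $x\neq0$, and fix all other points. The set $D_1=y(\{1\}\times\Z/\varrho)$ is a cycle of $a_1$ of odd length. It contains $F\times\{0\}$, so it contains $o$ and meets every cycle of $a_0$. This gives a ladder and proves (2).

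The estimate \eqref{e:size} shows that there are fewer than $2^p$ matrices of size $4\times4$ over the free algebra reduced modulo $p$ and truncated above degree $3t$. Since $2^p\leq|X|+1$, exhaustive calculation constructs $\overline{\mathcal R}$, $F$ and the remaining data in time polynomial in $|X|$. This proves (3).
\end{proof}

\section{A strategy for proving Theorem \ref{t:tech}}\label{s:strategy}

\begin{definition}\label{d:system}
A \emph{system} consists of:
\begin{itemize}
\item a finite presentation of a group $\G$ with finite abelianization, and elements $a_0,\dots,a_{h-1}\in\G$, each conjugate to its square;
\item a finite set $C$ of \emph{colours}, subsets $D_0=C,D_1,\dots,D_h=O$ of $C$, and disjoint $U_j,V_j\subseteq D_j$ with $D_j\ssm(U_j\cup V_j)\subseteq D_{j+1}$;
\item a finite list of \emph{forbidden patterns} $((\g_1,c_1),\dots,(\g_l,c_l))$, with $l\geq1$, $\g_i\in\G$ and $c_i\in C$.
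\end{itemize}
A \emph{model} is a transitive $\G$-set $I$ with a colouring $\chi:I\to C$ that satisfies two conditions. First, no forbidden pattern occurs: there is no $x\in I$ with $\chi(\g_ix)=c_i$ for all $i$. Secondly, the preimages of the sets $D_j,U_j,V_j$ form a ladder. In particular, exactly one point $o$ has its colour in $O$.
\end{definition}

The equations $a_jD_j=D_j$ and $a_jU_j=V_j$ amount to the absence of finitely many patterns of length two, and we always put these on the list. The isomorphism class of a model determines, and is determined by, the function $\g\mapsto\chi(\g o)$.

We shall write down finitely many relations that hold among certain permutations of $m$ copies of $I\times I$ and two further points, whatever the model $I$. These define a group $\wt G$, and $G$ will be its commutator subgroup. A subset of $I\times I$ is represented in $\wt G$ by a copy of $\Alt(m)$, which permutes the $m$ copies of that subset.

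The difficulty is that, in an abstract group, the infinitely many translates of these subgroups need not behave like subsets. This is why we use $I\times I$. The group $\G\times\G$ moves a condition on the first coordinate and a condition on the second independently, so finitely many relations control all such pairs. On the diagonal the two kinds of condition agree. Thus all the conditions are compatible there (Lemma \ref{l:diag}).

The proof then has four steps. In Step 1 we read off a model from any quotient of $\wt G$ in which the subgroup representing $(o,o)$ survives. In Step 2 we use the ladder to show that this subgroup normally generates the commutator subgroup, provided that the $a_j$ have finite order. In Steps 3 and 4 we assume that the model is unique, and show that the conjugates of a $3$-cycle satisfy the defining relations of an alternating group.

\section{The group of a system}\label{s:group}

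\subsection{The presentation}
Fix a system, and let $Y$ consist of the generators of $\G$ and their inverses. The set of \emph{types} is
\[
K=\{(c,c,1)\mid c\in C\}\cup\{(c,c',0)\mid c,c'\in C,\text{ not both in }O\}.
\]
In a model, $(x,y)\in I\times I$ has type $(\chi(x),\chi(y),\epsilon)$, where $\epsilon=1$ exactly when $x=y$. For $S,S'\subseteq C$ we write $S\times S'$ for the set of types with first entry in $S$ and second entry in $S'$, omitting the braces around singletons. Let $\Delta$ be the set of types with last entry $1$, and let $B=O\times O\subseteq\Delta$.

Put $\Phi=(\G\times\G)*\<u\mid u^2\>*\<v\mid v^2\>$. It acts on $I\times I$: the element $u$ exchanges $(x,x)$ with $(x,o)$, the element $v$ exchanges $(x,x)$ with $(o,x)$, and each fixes all remaining points. The points with type in
\[
P_u=B\cup\big(K\ssm(\Delta\cup(C\times O))\big),\qquad P_v=B\cup\big(K\ssm(\Delta\cup(O\times C))\big)
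\]
are fixed by $u$ and by $v$ respectively. The diagonal is fixed pointwise by
\[
z_\g=u(\g,1)^{-1}u(\g,\g)\quad\text{and}\quad z'_\g=v(1,\g)^{-1}v(\g,\g).
\]

Let $[m]=\{1,\dots,m\}$ and $R=[m]\sqcup\{\infty,\infty'\}$. We call the elements of $R$ \emph{rows}. Put $A=\Alt([m])$ and $A^+=\Alt(R)$. The group $\wt G$ will be a quotient of $\Phi^m*A^K*A^+$, and we use the following notation.

For $\phi\in\Phi$, let $\phi_i$ be its copy in the $i$th factor $\Phi_i$ of $\Phi^m$. When $\phi$ is used as an element of $\wt G$, it means $\phi_1\cdots\phi_m$. For $P\subseteq K$ and $\sigma\in A$, let $P(\sigma)\in A^K$ have coordinates $\sigma$ on $P$ and $1$ elsewhere. So $P$ also denotes a homomorphism with domain $A$, and $\cj\phi P$ denotes its conjugate by $\phi$. We write $\iota$ for the homomorphism given by $P=K$. We identify $\sigma\in A\leq A^+$ with $B(\sigma)$, and accordingly write the elements of the factor $A^+$ as $B(\sigma)$, $\sigma\in A^+$. For $J\subseteq R$, let $\wt G_J$ be generated by $B(\Alt(J))$, the groups $\kappa(\Alt(J\cap[m]))$ for $\kappa\in K$, and the $\Phi_i$ for $i\in J\cap[m]$.

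Besides the identification just made, we impose the following relations.
\begin{itemize}
\item[(R1)] $\wt G_J$ commutes with $\wt G_{J'}$ whenever $J\cap J'=\emptyset$.
\item[(R2)] $\cj{\iota(\sigma)}{\phi_i}=\phi_{\sigma(i)}$.
\item[(R3)] For $\g\in Y$ and $c\in C$, conjugation by $(1,\g)$ fixes $c\times C$, conjugation by $(\g,1)$ fixes $C\times c$, and conjugation by $(\g,\g)$ fixes $\Delta$.
\item[(R4)] Conjugation by $(a_j,1)$ fixes $D_j\times C$ and takes $U_j\times C$ to $V_j\times C$. Conjugation by $(1,a_j)$ fixes $O\times D_j$ and takes $O\times U_j$ to $O\times V_j$.
\item[(R5)] For each forbidden pattern and all $\sigma_1,\dots,\sigma_l\in A$, the left-normed commutator of the elements $\cj{(\g_i,1)^{-1}}{(c_i\times C)}(\sigma_i)$, $1\leq i\leq l$, is trivial. (If $l=1$, the element itself is trivial.)
\item[(R6)] Each $\psi_i$ commutes with $P(A)$ when $(\psi,P)$ is $(u,P_u)$, $(v,P_v)$, $(z_\g,\Delta)$ or $(z'_\g,\Delta)$, with $\g\in Y$.
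\end{itemize}

It is enough to impose (R1) and (R2) on generators, so this is a finite presentation. Relation (R3) extends to all $\g\in\G$. So does (R6), by (R3), the identity $z_{\g\g'}=z_{\g'}\cdot(\g',\g')^{-1}z_\g(\g',\g')$ and its analogue for $z'$.

The abelianization of $\wt G$ is finite, because that of $\Phi$ is. We define
\[
G=[\wt G,\wt G].
\]
The Reidemeister--Schreier process computes a finite presentation of $G$.

For each model $I$, the group $\wt G$ acts on
\[
\Sigma=\Sigma^\circ\sqcup\{\infty,\infty'\},\qquad\text{where }\Sigma^\circ=I\times I\times[m].
\]
We say that $(p,i)$ lies in row $i$, and we identify $R$ with a subset of $\Sigma$ by sending $i\in[m]$ to $((o,o),i)$. The element $\phi_i$ sends $(p,i)$ to $(\phi p,i)$. The element $P(\sigma)$ sends $(p,i)$ to $(p,\sigma(i))$ when the type of $p$ is in $P$. The group $B(A^+)$ permutes $R$. In each case all other points are fixed. Relations (R1) and (R6) hold because the supports are disjoint, and (R2)--(R4) are immediate. The commutator in (R5) moves $((x,y),i)$ only if the pattern occurs at $x$, so it acts trivially.

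\subsection{Commuting subgroups}
Let $Q$ be any quotient of $\wt G$. We keep the same notation for images in $Q$, and write $Q_J$ for the image of $\wt G_J$. By (R1) and (R2), each $\phi\in\Phi$ normalizes every $Q_J$ and commutes with $\iota(A)$. Also $\cj{\iota(\sigma)}{Q_J}=Q_{\sigma J}$ for $J\subseteq[m]$.

For $\beta=\cj\phi P$, put $\bar\beta=\cj\phi{(K\ssm P)}$. The groups $\beta(A)$ and $\bar\beta(A)$ commute, and $\beta(\sigma)\bar\beta(\sigma)=\iota(\sigma)$. Thus $\bar\beta$ depends only on the homomorphism $\beta$. Call an element \emph{narrow} if it lies in $Q_J$ for some $J\subseteq[m]$ with $|J|\leq3$. Let $L(\beta)$ be the subgroup generated by the narrow elements that commute with $\bar\beta(A)$. Then $\cj\phi{L(\beta)}=L(\cj\phi\beta)$. Since $A$ is generated by $3$-cycles, we have $\cj\phi{P'}(A)\leq L(\cj\phi P)$ whenever $P'\subseteq P$.

\begin{lemma}\label{l:sep}
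The subgroups $L(\beta)$ and $L(\bar\beta)$ commute.
\end{lemma}

\begin{proof}
Let $x\in Q_J$ commute with $\bar\beta(A)$ and let $y\in Q_{J'}$ commute with $\beta(A)$, where $J,J'\subseteq[m]$ have at most three elements. Choose $\sigma\in A$ with $\sigma J\cap J'=\emptyset$. Conjugation by $\beta(\sigma)$ fixes $y$ and sends $x$ to $\cj{\iota(\sigma)}x\in Q_{\sigma J}$. Now apply (R1).
\end{proof}

For $\g\in\G$ and $c\in C$, put
\[
\alpha_{\g,c}=\cj{(\g,\g')^{-1}}{(c\times C)},\qquad
\beta_{\g,c}=\cj{(\g',\g)^{-1}}{(C\times c)},\qquad
\delta_{\g,c}=\cj{(\g,\g)^{-1}}{(c,c,1)}.
\]
By (R3), the first two do not depend on $\g'$, and $\Delta(\sigma)=\prod_c\delta_{\g,c}(\sigma)$ for every $\g$. Let $H$ be generated by all the groups $\delta_{\g,c}(A)$, and let $H_{\g,c}$ be the normal closure of $\delta_{\g,c}(A)$ in $H$. These groups are perfect. Since $\delta_{\g,c}(A)=[\delta_{\g,c}(A),\Delta(A)]$, the subgroup $\Delta(A)$ normally generates $H$. By (R3), $\bar\Delta(A)$ centralizes $H$, so $\iota(\sigma)$ acts on $H$ as $\Delta(\sigma)$ does.

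\begin{lemma}\label{l:diag}
We have $H_{\g,c}\leq L(\alpha_{\g,c})\cap L(\beta_{\g,c})$. For fixed $\g$, the groups $H_{\g,c}$, $c\in C$, commute with one another and generate $H$.
\end{lemma}

\begin{proof}
Write $\beta=\beta_{\g,c}$. By Lemma \ref{l:sep}, the product $\Pi=L(\beta)L(\bar\beta)$ is a group in which both factors are normal. Suppose that $\phi\in\G\times\G$ has second coordinate $\g$. Then $\beta=\cj{\phi^{-1}}{(C\times c)}$, so for each type $\kappa$ the group $\cj{\phi^{-1}}\kappa(A)$ lies in one of the two factors. Hence $\cj{\phi^{-1}}P(A)\leq\Pi$ for every $P\subseteq K$.

Taking $\phi=(\g',\g)$ gives $\alpha_{\g',c'}(A)\leq\Pi$ for all $\g'$ and $c'$. Taking $\phi=(\g,\g)$ gives $\Delta(A)\leq\Pi$. In the conjugate of $A^K$ by $(\g',\g')^{-1}$ we have
\[
\delta_{\g',c'}(A)=[\alpha_{\g',c'}(A),\Delta(A)].
\]
Therefore $H\leq\Pi$. Now $\delta_{\g,c}(A)\leq L(\beta)$, and $\delta_{\g,c'}(A)\leq L(\bar\beta)$ for $c'\neq c$. The same inclusions follow for the normal closures $H_{\g,c}$ and $H_{\g,c'}$, which therefore commute. Exchanging the coordinates gives $H_{\g,c}\leq L(\alpha_{\g,c})$. Finally, the product of the $H_{\g,c}$ over $c\in C$ is normal in $H$ and contains $\Delta(A)$, so it equals $H$.
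\end{proof}

Conjugating by $(\g,\g')$ and applying Lemma \ref{l:sep}, we obtain:
\begin{equation}\label{e:star}
\cj{(\g,\g')}{(H_{\g,c}\cap H_{\g',c'})}\ \text{ commutes with }\kappa(A)\text{ for all }\kappa\notin c\times c'.
\end{equation}

\section{The proof of Theorem \ref{t:tech}}\label{s:proof}

\subsection*{Step 1: finding a model in a quotient}
Let $T\subseteq\G$ be a finite set containing $1$, and let $\eta:T\to C$ satisfy $\eta(1)\in O$. Define $H_\eta$ to be the largest perfect subgroup of $\bigcap_{\g\in T}H_{\g,\eta(\g)}$. It is normal in $H$.

Suppose that $E$ is a perfect normal subgroup of $H$ and that $\g\in\G$. Then $E=[E,H]$ is the product of the commuting subgroups $E_c=E\cap H_{\g,c}$, and hence of their derived subgroups $E_c'$. These are perfect, because $E_c\leq E_c'Z(E)$. It follows that, for finite $T'\supseteq T$, the group $H_\eta$ is the product of the $H_{\eta'}$ over all extensions $\eta'$ of $\eta$ to $T'$. In particular, for each $T$,
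\begin{equation}\label{e:base}
B(A)\leq\prod_{c\in O}H_{1,c}=\prod_{\eta}H_\eta .
\end{equation}

Call a function $\omega:\G\to C$ with $\omega(1)\in O$ \emph{live} if $H_{\omega|T}\neq1$ for all $T$. By the preceding paragraph and K\"onig's lemma, each $\eta$ with $H_\eta\neq1$ extends to a live function.

\begin{lemma}\label{l:live}
Every live function is of the form $\g\mapsto\chi(\g o)$ for some model. If $Q$ is finite then so is the model.
\end{lemma}

\begin{proof}
Let $\omega$ be live. In each of the arguments below, $E$ denotes $H_{\omega|T}$ for a set $T$ containing all the elements at which $\omega$ is evaluated. The group $A$ acts faithfully on $E$ through $\iota$. Otherwise, since $A$ is simple, the normal subgroup $C_H(E)$ would contain $\Delta(A)$ and hence $H$, and the non-trivial perfect group $E$ would be abelian.

We claim that if $\omega(g)\in O$ then $\omega(\g g)=\omega(\g)$ for all $\g$. Since $\omega(1)\times\omega(g)\subseteq\Delta$, statement \eqref{e:star} shows that $\bar\Delta(A)$ centralizes $\cj{(1,g)}E$. By (R3) it also centralizes $\cj{(\g,\g g)}E$. If $\omega(\g)\neq\omega(\g g)$ then, by \eqref{e:star}, so does $\Delta(A)$. Then $\iota(A)$ centralizes $E$, a contradiction.

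Thus $\omega^{-1}(O)$ is the subgroup $\G_\omega=\{g\mid\omega(\g g)=\omega(\g)\text{ for all }\g\}$. The function $\omega$ induces a colouring of $I=\G/\G_\omega$ in which exactly one point has its colour in $O$.

Suppose that a forbidden pattern occurs, so that $\omega(\g_i\g)=c_i$ for some $\g$ and all $i$. By Lemma \ref{l:diag}, $\alpha_{\g_i\g,c_i}(\sigma)$ acts on $E$ as $\iota(\sigma)$ does. The conjugate of (R5) by $(\g,1)^{-1}$ then shows that every left-normed commutator of length $l$ in $A$ is trivial, which is false. So $I$ is a model.

The groups $H_{\g,c}$ depend only on $c$ and the image of $(\g,\g)$ in $Q$. For given $\g$, the non-abelian group $E$ lies in at most one of them. Hence $\omega(\g)$ depends only on that image, and $I$ is finite if $Q$ is.
\end{proof}

\subsection*{Step 2: the normal closure of the base point}

\begin{lemma}\label{l:ladder}
If the elements $(a_j,1)$ and $(1,a_j)$ have finite order in $Q$, then the normal closure $N$ of $B(A)$ in $Q$ is $[Q,Q]$.
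\end{lemma}

\begin{proof}
We work in $Q/N$ and consider the sequence of sets
\[
K=D_0\times C,\ \dots,\ D_h\times C=O\times D_0,\ \dots,\ O\times D_h=B.
\]
We show, from right to left, that each defines the trivial homomorphism. This is true of $B$. Let $D$ be an earlier term, and let $a,U,V$ be the element and the sets associated with it in (R4). Suppose that the next term $D'$ is trivial. Then so is each $P\subseteq D'$, because $P(A)=[P(A),D'(A)]$. Hence $D(\sigma)=U(\sigma)V(\sigma)$. As $\cj aD=D$ and $\cj aU=V$, we get $\cj aV=U$.

The element $a$ has finite order and is conjugate to its square, so its order is odd. It exchanges $U$ and $V$, and therefore $U=V$. But $U(A)$ and $V(A)$ commute and are perfect, so they are trivial, and so is $D$.

Thus $A^K$ dies in $Q/N$, as does the simple group $A^+$. By (R2) we now have $\phi_i=\phi_j$ for all $\phi,i,j$. Since $\Phi_1$ commutes with $\Phi_2$, the group $Q/N$ is abelian. Finally, $N$ is perfect, so $N=[Q,Q]$.
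\end{proof}

If there is no live function, then $B(A)=1$ in $Q$ by \eqref{e:base}. Suppose that the system has no finite model. Lemmas \ref{l:live} and \ref{l:ladder} then show that every finite quotient of $\wt G$ is abelian. A subgroup of finite index in $G$ contains a normal subgroup of finite index in $\wt G$, and hence contains $G$. This proves part (1) of the theorem.

From now on we assume that the $a_j$ have finite order, and we take $Q=\wt G$. Then $N=G$. If there is no model, it follows that $G=1$. It remains to treat the case of a single, finite model $I$.

\subsection*{Step 3: the stabilizer of the base point}
Put $\omega(\g)=\chi(\g o)$. No other function is live, so \eqref{e:base} gives $B(A)\leq H_{\g,\omega(\g)}$ for all $\g$.

\begin{lemma}\label{l:type}
Let $\phi\in\G\times\G$ and $p=\phi(o,o)$. Then $\cj\phi B(A)$ commutes with $\kappa(A)$ for each $\kappa$ other than the type of $p$.
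\end{lemma}

\begin{proof}
Write $\phi=(\g,\g)(1,g)$. By \eqref{e:star}, the only $\kappa$ in doubt is the one, if it exists, that differs from the type of $p$ in the last entry alone.

If $p$ is on the diagonal, then $\omega(g)\in O$ and $\omega(1)\times\omega(g)\subseteq\Delta$. By \eqref{e:star}, $\bar\Delta(A)$ centralizes $\cj{(1,g)}B(A)$, and by (R3) it centralizes $\cj\phi B(A)$. One factor of $\bar\Delta(\sigma)$ is $\kappa(\sigma)$, and all the others centralize $\cj\phi B(A)$, so $\kappa(\sigma)$ does too.

If $p$ is off the diagonal, then $\omega(g)\notin O$ and $\omega(1)\times\omega(g)$ is disjoint from $\Delta$. The same argument applies, with $\Delta$ in place of $\bar\Delta$.
\end{proof}

Let $\Psi\leq\Phi$ consist of the elements $\psi$ such that every $\psi_i$ commutes with $B(A)$.

\begin{lemma}\label{l:stab}
The stabilizer of $(o,o)$ in $\Phi$ is contained in $\Psi$.
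\end{lemma}

\begin{proof}
Let $(\psi,P)$ be a pair from (R6), now with any $\g\in\G$. Let $\phi\in\G\times\G$ be such that $\phi(o,o)$ has its type in $P$. Then $\psi_i\in L(\bar P)$, while $\cj\phi B(A)\leq L(P)$ by Lemma \ref{l:type}. Lemma \ref{l:sep} gives
\begin{equation}\label{e:fix}
\psi\phi\Psi=\phi\Psi.
\end{equation}
In particular $u$, $v$, $z_\g$ and $z'_\g$ lie in $\Psi$, so
\begin{equation}\label{e:swap}
u(\g,\g)\Psi=(\g,1)\Psi,\qquad v(\g,\g)\Psi=(1,\g)\Psi.
\end{equation}
If $go=o$, then $u$ and $v$ fix $(g,g)\Psi$ by \eqref{e:fix}. It follows from \eqref{e:swap} that $(1,g)$ and $(g,1)$ lie in $\Psi$. Hence the rule $\phi(o,o)\mapsto\phi\Psi$, for $\phi\in\G\times\G$, defines a $(\G\times\G)$-equivariant map $I\times I\to\Phi/\Psi$. It commutes with $u$ and $v$, by \eqref{e:fix} at their fixed points and by \eqref{e:swap} elsewhere. So it is $\Phi$-equivariant, and the lemma follows.
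\end{proof}

\subsection*{Step 4: recognizing the alternating group}
We use Carmichael's theorem \cite{Ca} that
\[
\Alt(n+2)\cong\<x_1,\dots,x_n\mid x_i^3=1,\ (x_ix_j)^2=1\ (i\neq j)\>.
\]
For $i\in[m]$ put $x_i=B((\infty\ \infty'\ i))$. If $i,j,k\in[m]$ are distinct and $\pi=(j\ \infty)(k\ \infty')$, then
\begin{equation}\label{e:conj}
x_i=\cj{B(\pi)}{B((j\ k\ i))}.
\end{equation}
By (R1), $B(\pi)$ commutes with $\Phi_i$, and $x_i$ commutes with $\Phi_l$ for $l\neq i$. Hence $\Psi$ centralizes $x_i$. By Lemma \ref{l:stab} we may define, for $(p,i)\in\Sigma^\circ$,
\[
x_{(p,i)}=\cj\phi{x_i}=\cj{\phi_i}{x_i},\qquad\text{where }\phi\in\Phi\text{ and }\phi(o,o)=p.
\]

Let $\wt G^\circ$ be generated by $\Phi^m$ and $A^K$. We claim that $\cj g{x_s}=x_{gs}$ for all $g\in\wt G^\circ$ and $s\in\Sigma^\circ$. This is clear for $g\in\Phi^m$. Let $g=\kappa(\sigma)$, with $\sigma$ a $3$-cycle, and let $s=(\phi(o,o),i)$ with $\phi\in\G\times\G$. Choose $j,k$ in \eqref{e:conj} outside the support of $\sigma$. Then $g$ commutes with $\cj\phi B(\pi)$, by (R1). By Lemma \ref{l:type}, $g$ acts on $\cj\phi B(A)$ as $\iota(\sigma)$ does if $\kappa$ is the type of $\phi(o,o)$, and trivially otherwise. The claim follows on conjugating \eqref{e:conj} by $\phi$.

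The action of $\wt G^\circ$ on $\Sigma^\circ$ is $2$-transitive. Indeed, $\Phi^m$ and $\iota(A)$ together are transitive on ordered pairs of points in different rows. Given two points in the same row, we can move one of them into $R$ using $\Phi^m$, and then change its row using $B(A)$, which fixes the other.

Since $x_1^3=(x_1x_2)^2=1$, the elements $x_s$ satisfy Carmichael's relations. The subgroup that they generate is normalized by $\wt G^\circ$ and contains $B(A^+)=\<x_1,\dots,x_m\>$. It is therefore the normal closure of $B(A^+)$ in $\wt G$, which is $N=G$. Thus $G$ is a quotient of $\Alt(m|I|^2+2)$. Since $x_s$ acts on $\Sigma$ as $(\infty\ \infty'\ s)$, the action gives an isomorphism $G\to\Alt(\Sigma)$. This completes the proof of Theorem \ref{t:tech}. \qed

\section{Alternating groups}\label{s:alt}

Theorem \ref{t:main} for the series $\Alt(n)$ follows at once from Theorem \ref{t:tech} and the next proposition. The proof records a computation in an array indexed by tuples, as in \cite{Fa}.

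\begin{proposition}\label{p:system}
There is an algorithm that converts a Turing machine $M$ into a system with the following properties. If $M$ accepts, there is exactly one model; it is finite, and its size exceeds the running time of $M$. If $M$ rejects, there is no model. In both of these cases the $a_j$ have finite order. If $M$ runs for ever, there is no finite model.
\end{proposition}

\begin{proof}
Let $\Lambda,a_0,a_1$ be given by Proposition \ref{p:seed}. In a $\Lambda$-set with a ladder, the \emph{label} of a point is the list of those sets $D_j,U_j,V_j$ that contain it. Let $C_0$ be the finite set of all lists compatible with the inclusions and disjointness in Definition \ref{d:ladder}. Call a label \emph{basic} if it includes $D_2$.

We first build a machine $M^\dagger$ with a single tape, whose cells are numbered $0,1,2,\dots$. It simulates $M$ and rejects if $M$ does. If $M$ accepts, it computes the $\Lambda$-set of Proposition \ref{p:seed} and numbers its points $0,\dots,r-1$, with $o=0$. It then puts indelible marks on its tape:
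\begin{itemize}
\item the label of $x$ in cell $x$, for $x<r$;
\item the name of $\lambda$ in cell $x+r\cdot\lambda(x)$, for $x<r$ and each generator $\lambda$ of $\Lambda$;
\item the sign $\#$ in cell $r$.
\end{itemize}
A cell may carry several marks, and marks are made at no other time. Then $M^\dagger$ accepts. By Proposition \ref{p:seed}(3), there is $k\geq2$, independent of $M$, such that the whole run takes fewer than $r^k-1$ steps.

Let $\Lambda_1=\Lambda*\<s,s'\mid s'^2,(ss')^2\>$ and $\G=\Lambda_1^{2k}$. This group has finite abelianization. A colour consists of $2k$ labels from $C_0$, a truth value $\epsilon_{ij}$ for each ordered pair of distinct coordinates, and an \emph{entry}. An entry is a tape symbol of $M^\dagger$, marks included, together with a state if the head is present. The set $O$ consists of the colours whose labels are all basic. The sets of the ladder are indexed lexicographically by pairs $(i,j)$ with $i\leq2k$ and $j\in\{0,1\}$. They are defined by requiring the first $i-1$ labels to be basic and the $i$th to include $D_j$, $U_j$ or $V_j$ respectively. The corresponding element of $\G$ is $a_j$ in the $i$th factor, which has finite order if $M$ halts.

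Any condition on the colours of finitely many given translates of a point, imposed at every point, can be expressed by forbidden patterns. We impose four groups of such conditions, noting their effect on a model $I$ as we go.

\smallskip
(a) \emph{The $i$th label is unchanged by the generators of the other factors.}

An element $(\lambda_1,\dots,\lambda_{2k})$ then fixes $o$ if and only if the $i$th label of $\lambda_io$ is basic for every $i$, that is, if and only if every $\lambda_i$ fixes $o$. So the stabilizer of $o$ is a product $\prod_i\Lambda^{(i)}$, and $I=\prod_i\Lambda_1/\Lambda^{(i)}$. Denote the base point of each factor by $0$. The $i$th label of $(x_1,\dots,x_{2k})$ depends only on $x_i$, and is basic exactly when $x_i=0$.

\smallskip
(b) \emph{The value $\epsilon_{ij}$ is unchanged when a generator is applied to coordinates $i$ and $j$ simultaneously, or to any other coordinate. If $x_i=0$, then $\epsilon_{ij}$ is true exactly when $x_j=0$. Also $s'0=0$.}

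At a point with $x_i=\lambda0$ and $x_j=\lambda'0$, the value $\epsilon_{ij}$ is then true exactly when $\lambda^{-1}\lambda'\in\Lambda^{(j)}$. Taking $\lambda\in\Lambda^{(i)}$ and $\lambda'=1$ shows that $\Lambda^{(i)}\leq\Lambda^{(j)}$. Thus $I=X^{2k}$ for a transitive $\Lambda_1$-set $X$, and $\epsilon_{ij}$ means that $x_i=x_j$. From now on our conditions may involve equations such as $x_i=\lambda x_j$ and $x_i=\lambda0$. We require equal coordinates to have equal labels.

Let $X_0$ be the orbit of $0$ under $\<s\>$, and let $\rho\leq\infty$ be its size. Note that $s's^n0=s^{-n}0$. To form the \emph{successor} of $(x_1,\dots,x_k)\in X^k$, find the least $l$ with $sx_l\neq0$ and apply $s$ to $x_1,\dots,x_l$. If there is no such $l$, the tuple is \emph{last}. Starting from $(0,\dots,0)$, taking successors amounts to counting in base $\rho$; if $\rho=\infty$, only the first coordinate changes. We regard the first $k$ coordinates of a point of $I$ as a time and the others as the address of a cell.

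\smallskip
(c) \emph{The entries at time $(0,\dots,0)$ describe the initial configuration of $M^\dagger$. The entry in a cell at the successor of a given time is obtained by the rules of $M^\dagger$ from the entries in that cell and its neighbours, an accepting configuration being repeated. The head is never in the last cell, the rejecting state never occurs, and only the accepting state may occur at the last time.}

By induction, the entries at the times and addresses reached by counting record the run of $M^\dagger$. So there is no model if $M$ rejects, and $M$ accepts if $\rho$ is finite. In particular, there is no finite model if $M$ runs for ever.

\smallskip
(d) \emph{A cell marked $\#$ has address $(0,s0,0,\dots,0)$. A cell marked $\lambda$ has an address of the form $(x,\lambda x,0,\dots,0)$. A cell marked with a label has address $(x,0,\dots,0)$, where $x$ has that label.}

Suppose that $M$ accepts. Cell number $r$ is marked $\#$, which forces $\rho=r$. The other marks then show that $X_0$ is $\Lambda$-invariant, with the action and labels computed by $M^\dagger$. By transitivity $X=X_0$, and the entries are determined by (c). So there is at most one model. Conversely, let $s$ and $s'$ act on the computed set $\{0,\dots,r-1\}$ by $x\mapsto x+1$ and $x\mapsto-x$ modulo $r$. The run of $M^\dagger$ fits into the array, by the choice of $k$, and we obtain a model with $r^{2k}$ points.
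\end{proof}

\section{Classical groups}\label{s:classical}

We now prove Theorem \ref{t:main} for a classical series over $\mathbb F_q$. Put $e=q^2-1$ and $m=10e$. Let $G$ be the group that Theorem \ref{t:tech} associates with the system of Proposition \ref{p:system}. If $M$ accepts, we identify $G$ with $\Alt(\Sigma)$.

For a finite set $\Sigma$, the natural module of the $|\Sigma|$th group in the series is $W_0\oplus\bigoplus_{s\in\Sigma}W_s$. In the linear case $W_0=0$ and the $W_s$ are lines. Otherwise the sum is orthogonal, $W_0$ is anisotropic, and the $W_s$ are copies of a hyperbolic plane. Let $\Cl_\Sigma$ be the corresponding group $\mathrm{SL}$, $\mathrm{Sp}$, $\mathrm{SU}$ or $\Omega$. It contains $\Alt(\Sigma)$, permuting the $W_s$. For $J\subseteq\Sigma$, let $\Cl_J$ be generated by the root subgroups whose roots involve only indices in $J$. Each root involves at most two indices. The group $\Cl_R$ is a fixed finite quasisimple group, of the same type, that contains $A^+$.

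We use the Curtis--Tits theorem \cite[Theorem 2.9.3]{GLS}. It states that the universal version of a finite group of Lie type, of twisted rank at least three, is the universal completion of the amalgam of the subgroups $\<X_{\pm\alpha},X_{\pm\beta}\>$. Here $\alpha,\beta$ run over the fundamental roots and $X_\alpha$ denotes a root subgroup.

\subsection{The quasisimple group}
Let $G^\circ=G\cap\wt G^\circ$. This is the kernel of a computable map from $\wt G^\circ$ to a finite group, so we can compute a finite generating set for it. Define $G^\flat$ to be the quotient of $G*\Cl_R$ in which $B(\sigma)$ is identified with $\sigma\in A^+\leq\Cl_R$, and $G^\circ$ commutes with $\Cl_{\{\infty,\infty'\}}$.

Since $A^+$ normally generates $\Cl_R$, the image of $G$ normally generates $G^\flat$. So $G^\flat$ is trivial if $M$ rejects, and has no non-trivial finite quotient if $M$ runs for ever.

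\begin{lemma}\label{l:CT}
If $M$ accepts, the natural map $G^\flat\to\Cl_\Sigma$ is an isomorphism.
\end{lemma}

\begin{proof}
The group $\wt G^\circ$ is $2$-transitive on $\Sigma^\circ$, and its normal subgroup $G^\circ$ contains a $3$-cycle. By Jordan's theorem $G^\circ=\Alt(\Sigma^\circ)$, the stabilizer of $\infty$ and $\infty'$ in $G$.

For $J\subseteq\Sigma$ with $2\leq|J|\leq4$, choose $g\in G$ with $gJ\subseteq R$. Define $\vartheta_J:\Cl_J\to G^\flat$ by conjugating by $g$ in $\Cl_\Sigma$, mapping $\Cl_R$ to $G^\flat$, and conjugating back in $G^\flat$. This map is unchanged if $g$ is multiplied on the left by an element of $A^+$. If $J=\{s,t\}$, we may therefore assume that $g(s,t)=(\infty,\infty')$. Two such choices differ by an element of $G^\circ$, so $\vartheta_{\{s,t\}}$ is independent of $g$. The groups $\Cl_{\{s,t\}}$ with $s,t\in J$ generate $\Cl_J$. Hence every $\vartheta_J$ is independent of $g$, and these maps are compatible with inclusions.

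Choose fundamental roots by ordering $\Sigma$ with $R$ last. The Curtis--Tits theorem combines the $\vartheta_J$ into a homomorphism $\vartheta$ from the universal version of $\Cl_\Sigma$ to $G^\flat$. On the subgroup generated by the $X_{\pm\alpha}$ with $\alpha$ fundamental and supported in $R$, it factors through the given map $\Cl_R\to G^\flat$. The universal version differs from $\Cl_\Sigma$ only for orthogonal groups with $q$ odd. In that case it is the spin group, and the kernel of order two lies in the subgroup just mentioned, which is itself a spin group. So $\vartheta$ descends to $\Cl_\Sigma$, and is a section of the natural map.

The image of $\vartheta$ contains $\Cl_R$. A $3$-cycle on consecutive points of $\Sigma$ lies in a fundamental subgroup of type $A_2$, and $\vartheta$ sends it to the same $3$-cycle in $G$. These $3$-cycles generate $G$, so $\vartheta$ is onto.
\end{proof}

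\subsection{Removing the centre}
We need a word for a generator of the centre that can be written down without knowing $\Sigma$. For a non-zero scalar $\mu$, let $y_\mu$ act as $\mu$ on $W_0\oplus W_\infty\oplus W_{\infty'}$ and trivially on the other summands. Let $d_\mu$ act as $\mu^i$ on the summands in row $i$, for $i\in[m]$, and trivially on the others. Note that $\mu^e=1$. Let $\sigma\in A$ be a product of ten disjoint $e$-cycles with $\sigma(i)\equiv i+1\pmod e$, and put $c=\iota(\sigma)\in G$. Then
\begin{equation}\label{e:scalar}
[d_\mu,c]\,y_\mu=\mu\cdot\mathrm{Id}.
\end{equation}
If $\mu$ preserves the form, a vacuous condition in the linear case, then $d_\mu$ normalizes $\Cl_\Sigma$ and $[d_\mu,c]\in\Cl_\Sigma$. So $\mu\cdot\mathrm{Id}\in\Cl_\Sigma$ if and only if $y_\mu\in\Cl_\Sigma$. This holds if and only if $y_\mu\in\Cl_R$, since the determinant, spinor norm and Dickson invariant are unaffected by summands on which an isometry is trivial. The scalars with this property thus form a cyclic group that does not depend on $M$. Fix a generator $\mu$.

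Adjoin a generator $d$ to $G^\flat$, with the relations
\[
d^e=1,\qquad \cj dx=\cj{d_\mu}x\quad(x\in\Cl_R),\qquad[d,\phi_i\phi_j^{-1}]=1,
\]
where $\phi$ runs over the generators of $\Phi$ and $i,j\in[m]$. The elements $\phi_i\phi_j^{-1}$ lie in $G$ by (R2).

Suppose that $M$ accepts. The elements $\phi_i\phi_j^{-1}$ preserve each row, so they commute with $d_\mu$, and the new group maps onto $\Cl_\Sigma\rtimes\Z/e$. The group generated by these elements can move any two points $s,t$ in different rows into $R$. Hence $d$ acts on $\Cl_{\{s,t\}}$ as $d_\mu$ does. Such subgroups generate $\Cl_\Sigma$, since $\Sigma$ can be ordered with consecutive points in different rows. By Lemma \ref{l:CT}, the new group is therefore exactly $\Cl_\Sigma\rtimes\Z/e$.

Finally, add the relation $[d,c]\,y_\mu=1$. Let $G_M$ be the kernel of the map to $\Z/e$ that sends $d$ to $1$ and kills $G^\flat$. It has a computable finite presentation. If $M$ accepts, \eqref{e:scalar} shows that $G_M$ is $\Cl_\Sigma$ modulo its scalars, which is $\mathbf S_{|\Sigma|}$. In all cases $G_M$ is generated by conjugates of the image of $G^\flat$. So it is trivial if $M$ rejects, and has no non-trivial finite quotient if $M$ runs for ever. This completes the proof of Theorem \ref{t:main}. \qed

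\section{Consequences and limits}\label{s:cons}

\begin{proof}[Proof of Theorem \ref{t:rank}]
(1) Suppose that $\mathcal F$ has bounded rank. By the classification of finite simple groups, there is $d$ such that each member of $\mathcal F$ embeds in $\mathrm{GL}_d$ over some algebraically closed field. The existence of a non-trivial $d$-dimensional representation of a finitely presented group is expressed by a sentence in the language of fields. The theory of algebraically closed fields is decidable, so we can test whether this sentence holds in some such field. This test is the required algorithm.

If $\mathcal F$ has unbounded rank, then $\Alt(n)*\Alt(n)$ has a quotient in $\mathcal F$ for each $n\geq5$ \cite[Corollary 2.2]{BELS}. Take the groups $G_M$ for the alternating series. A separating algorithm, applied to $G_M*G_M$, would separate the accepting machines from the rejecting ones.

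(2) Apply Theorem \ref{t:main}, after making each machine idle for a fixed, sufficiently large number of steps.

(3) The argument is in the spirit of an example of Friedberg \cite{Fr}. Enumerate the finite presentations effectively as $\mathcal P_1,\mathcal P_2,\dots$, and let $n_i\leq\infty$ be the least index of a proper subgroup in the group presented by $\mathcal P_i$. Let $S$ be the set of $n\geq5$ such that $n\neq n_i$ for all $i\leq\sqrt n$. At most $\sqrt N+4$ of the integers $1,\dots,N$ lie outside $S$. If $\mathcal P_i$ presents $\Alt(n)$ with $n\in S$, then $n_i=n$ and so $n<i^2$. It therefore suffices to test $\mathcal P_i$ for a proper subgroup of index less than $i^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:cons}]
By Theorem \ref{t:main}(1), a computable bound as in (1) would bound the running time of accepting machines, and so decide acceptance.

For (2), let $\overline M$ be $M$ with acceptance and rejection exchanged. Form the direct product of $G_M$ for the first series and $G_{\overline M}$ for the second. It belongs to the first series if $M$ accepts, and to the second if $M$ rejects.

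For (3), take the alternating series. The profinite completion of $G_M$ is a finite alternating group if $M$ accepts, and is trivial otherwise. Section 7 of \cite{BW} gives an algorithm that converts a finite presentation into a compact non-positively curved square complex without changing the profinite completion. Given a torsion-free hyperbolic group that is not residually finite \cite{O1}, there is a non-trivial one with no non-trivial finite quotient \cite{KW}. With this input, the algorithmic form of the Belegradek--Osin construction \cite{BO} in \cite[Section 9]{BW} converts the fundamental groups of these complexes into torsion-free hyperbolic groups with the same profinite completions.
\end{proof}

When $M$ runs for ever, we control only the finite quotients of $G_M$. In particular, our methods leave the following question unanswered.

\begin{question}
Is there an algorithm that, given a finite presentation of a simple group, decides whether the group is finite?
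\end{question}

\end{document}
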